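\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Cayley graphs of classical groups]{The diameter of Cayley graphs of classical groups with a generator of almost linear support}
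\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babai conjectured that every connected Cayley graph of a non-abelian finite simple group $G$ has diameter at most a fixed power of $\log|G|$. We prove this for every generating set of a classical group of dimension $n$ that contains a non-identity element with an eigenspace of codimension at most $n/(\log\log|G|)^{20}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group generated by a set $S$. The \emph{Cayley graph} $\Gamma(G,S)$ joins each $x\in G$ to the elements $sx$ with $s\in S$. Its diameter is the least $\ell$ such that every element of $G$ is a product of at most $\ell$ elements of $S\cup S^{-1}$. The central problem about this quantity is due to Babai.

\begin{conj}[\cite{bs}]\label{babai}
There is an absolute constant $c$ such that $\diam(\Gamma(G,S))\le(\log|G|)^c$ for every non-abelian finite simple group $G$ and every generating set $S$.
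\end{conj}

For groups of Lie type of bounded rank the conjecture is a theorem, by work of Helfgott~\cite{helfgott}, Breuillard, Green and Tao~\cite{bgt}, and Pyber and Szab\'o~\cite{ps}. For $\Alt(n)$, Babai, Beals and Seress~\cite{bbs} proved it when $S$ contains a non-identity permutation moving at most $(1/3-\eps)n$ points. Bamberg, Gill, Hayes, Helfgott, Seress and Spiga~\cite{bghhss} raised this threshold to $0.63n$. Helfgott and Seress~\cite{hs} gave a quasipolynomial bound for all generating sets of $\Alt(n)$, and a polynomial bound has recently been obtained by Buci\'c, He and Ku\v{c}er\'ak (see \cite[Theorem~A.17]{sep} for the statement).

This leaves the classical groups of unbounded dimension. For a group of dimension $n$ over $\mathbb F_q$, Halasi, Mar\'oti, Pyber and Qiao~\cite{hmpq} proved the bound $q^{O(n(\log n)^2)}$. For untwisted groups in large characteristic, Bajpai, Dona and Helfgott~\cite{bdh} proved the bound $(\log|G|)^{O(n^4)}$.

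By a \emph{classical group} we mean a simple group $G=\widetilde G/Z(\widetilde G)$, where $\widetilde G$ is one of $\SL(V)$, $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$, $\Omega(V)$, the space $V$ has dimension $n$ over a finite field, and the sesquilinear form, if there is one, is non-degenerate. The \emph{support} $\supp(g)$ of $g\in G$ is the smallest codimension of an eigenspace of a lift of $g$, taken over the algebraic closure.

Pyber proposed to imitate the permutation case in three steps (see \cite{halasi,jm}). The first is to find a short word of support at most $\delta n$, for some fixed $\delta<1$. The second is to pass from there to an element of minimal support. The third is to bound the diameter once such an element is available. For groups generated by transvections, the third step was carried out by Halasi~\cite{halasi}, Garonzi, Halasi and Somlai~\cite{ghs}, and Eberhard~\cite{eberhard}. Jezernik and Mi\v{s}\v{c}i\v{c} have carried out the second step in $\SL_n(q)$ for elements of bounded support.

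\begin{thm}[\cite{jm}]\label{t:jm}
Let $s\ge2$, and let $S$ be a generating set of $\SL_n(q)$ containing an element $g\ne1$ with $\rank(g-1)\le s$. Then the diameter is at most $(n\log q)^{C(s)}$, where $C(s)=\exp(\exp(O(s^{10}\log s)))$.
\end{thm}

Our main result allows the support to be almost linear in $n$. It applies to all the classical families, and its exponent is absolute.

\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. Let $G$ be a classical group of dimension $n$, and let $S$ be a generating set of $G$ containing an element $g\neq1$ with
\[
\supp(g)\le \frac{n}{(\log\log|G|)^{20}}.
\]
Then $\diam(\Gamma(G,S))\le(\log|G|)^c$.
\end{thm}

If $\log q$ is bounded by a fixed power of $n$, the threshold has order $n/(\log n)^{20}$. In that range Theorem~\ref{main} completes the second and third steps of Pyber's programme up to a polylogarithmic factor in the support. It does not prove Conjecture~\ref{babai}, and it does not reach support $\delta n$. It is also vacuous when $\log\log|G|>n^{1/20}$, so it does not contain Theorem~\ref{t:jm} over fields of doubly exponential size.

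The theorem has a formulation that is uniform over all simple groups, and it extends to the directed Cayley graph $\vec\Gamma(G,S)$, in which inverses of generators may not be used.

\begin{cor}\label{cor}
There is an absolute constant $c$ such that, if $G$ is a non-abelian finite simple group and $S$ is a generating set containing an element $g\ne1$ whose conjugacy class has at most $|G|^{1/(\log\log|G|)^{21}}$ elements, then $\diam(\vec\Gamma(G,S))\le(\log|G|)^c$.
\end{cor}

\subsection{The main ideas}
The arguments of \cite{bbs,bghhss} reduce the support of a permutation $g$ by forming a word in $g$ and a random conjugate of $g$. For matrices this fails, because the commutator of $g$ with a generic conjugate has twice the support of $g$; see \cite[Section~1.4.2]{jm}. We argue by contradiction instead, and reduce supports in an auxiliary representation over the real numbers. Write $h$ for $\log_2|G|$, rounded up. There are four ingredients.

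\begin{itemize}
\item[(I1)] An element of small support has few conjugates by short words. By the pigeonhole principle, this gives a long chain of centralisers, witnessed by short words. We call such a configuration a \emph{ladder}.
\item[(I2)] If the diameter is large, then for a suitable new generating set the short words have a faithful approximate orthogonal representation of dimension polynomial in $h$. We call it a \emph{model}.
\item[(I3)] In a classical group, a subgroup containing a fair proportion of the short conjugates of one element cannot centralise nearly all the short conjugates of another.
\item[(I4)] Given a model and a long ladder, we take the non-trivial short word that is closest to the identity in the model. From it we build two words whose conjugates nearly always commute, in a way that (I3) forbids.
\end{itemize}

Several of the ideas come from elsewhere. The count in (I1) is in the spirit of the inequalities of Larsen and Pink~\cite{lp}. The extraction of a finite-dimensional representation from a random walk of small entropy, used in (I2), goes back to Ozawa~\cite{ozawa} and Erschler and Ozawa~\cite{eo}; we need a version with polynomial bounds. For (I3) we combine the uncrossing argument behind Harder--Narasimhan filtrations with the use of tensor powers, as in the escape lemmas of \cite{bdh,jm}. In (I4) we use the classical commutator argument from Jordan's theorem, in a form modelled on \cite{bbs}. We also use Nayak's entropy argument~\cite{nayak}, random hyperplane rounding~\cite{gw}, and Connes's method of passing to spectral projections~\cite{connes}.

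Section~\ref{s:basic} fixes notation and defines ladders and models. Section~\ref{s:machine} establishes (I1)--(I3). Section~\ref{s:proof} carries out (I4) and proves the results above. Section~\ref{s:closing} discusses the limits of the method.

\section{Basic concepts}\label{s:basic}

Throughout, $G$ is a classical group with natural module $V$ of dimension $n$, and $h=\lceil\log_2|G|\rceil\ge n$. The hypothesis of Theorem~\ref{main} forces $n\to\infty$ as $|G|\to\infty$, and finitely many groups can be absorbed into $c$. We therefore assume that $n$ is large in terms of all constants that have been fixed, and $o(\cdot)$ refers to $n\to\infty$. Groups act on the left, and $[x,y]=x^{-1}y^{-1}xy$.

\subsection{Words and ladders}
Let $\Sigma$ be a generating set of $G$. We write $|w|$ for the length of a word in $\Sigma\cup\Sigma^{-1}$, and $B(L)$ for the set of elements represented by words of length at most $L$. A word is \emph{non-trivial}, and two words \emph{commute}, if this is so in $G$. The following is a form of Milnor's lemma; compare \cite[Section~3]{emst}.

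\begin{lemma}\label{milnor}
If $u\neq1$, then $G$ is generated by at most $h$ conjugates $zuz^{-1}$ with $z\in B(h)$. In particular, every $y\ne1$ fails to commute with one of them.
\end{lemma}

\begin{proof}
Start with $u$. While the chosen conjugates generate a proper subgroup, that subgroup is not normal. It is therefore enlarged by adding the conjugate of some chosen element by some generator. The order at least doubles each time.
\end{proof}

\begin{defn}
A \emph{ladder of length $k$} consists of elements $u_1,\dots,u_k,y_1,\dots,y_k$ such that $[u_i,y_i]\ne1$ for all $i$, and $[u_i,y_j]=1$ whenever $i<j$. We write $\kappa(L)$ for the greatest length of a ladder contained in $B(L)$.
\end{defn}

In a ladder the centralisers $C_G(u_1,\dots,u_i)$ decrease strictly, so $\kappa(L)\le h$.

A random point $X$ of a $G$-set is \emph{$\eps$-invariant} if, for each $s\in\Sigma$, the laws of $X$ and $sX$ are within total variation distance $\eps$. For a random element of a conjugacy class, the action is understood to be conjugation.

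\begin{lemma}\label{folner}
Let $\omega$ be a point of a $G$-set, let $L\ge0$ be an integer and let $0<\eps<1$. For some $i\in[L,L+h/\eps]$, a uniformly random point of $B(i)\omega$ is $\eps$-invariant.
\end{lemma}

\begin{proof}
Since $(1+\eps)^{h/\eps}\ge|G|$, some $i$ in this range satisfies $|B(i+1)\omega|\le(1+\eps)|B(i)\omega|$.
\end{proof}

\subsection{Supports}
Support is subadditive and invariant under conjugation. If $\supp(x)<n/2$, the relevant eigenvalue is unique and so lies in the ground field. A unique scalar multiple $\hat x\in\mathrm{GL}(V)$ of a lift of $x$ then satisfies $\rank(\hat x-1)=\supp(x)$. Let $E(x)\le V$ be the image of $\hat x-1$, and let $E^*(x)\le V^*$ be the image of its transpose. Note that $E(x^{-1})=E(x)$ and $E(zxz^{-1})=zE(x)$.

\begin{lemma}\label{product}
Let $x_1,\dots,x_j$ have support $e$, where $je<n/2$, and let $x=x_1\cdots x_j$. Then $E(x)\le\sum_iE(x_i)$ and
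\[
\supp(x)\ge\dim\sum_iE(x_i)+\dim\sum_iE^*(x_i)-je.
\]
\end{lemma}

\begin{proof}
Factor $\hat x_i-1=\iota_i\varphi_i$ through a space of dimension $e$. Expanding the product gives $\hat x_1\cdots\hat x_j-1=\iota T\varphi$, where $\iota$ is the row of the $\iota_i$, $\varphi$ is the column of the $\varphi_i$, and $T$ is a block unitriangular matrix of size $je$. Its rank is below $n/2$, so $\hat x=\hat x_1\cdots\hat x_j$. Now apply Sylvester's rank inequality.
\end{proof}

We quote a theorem of Liebeck and Shalev. Its last assertion follows from the first because $G$ is generated by two elements~\cite{steinberg}.

\begin{thm}[{\cite[Theorem~1.1 and Section~5]{ls}}]\label{t:ls}
If $y\in G$ and $y\ne1$, then every element of $G$ is a product of $O(n/\supp(y))$ conjugates of $y$. In particular, $G$ is generated by $O(n/\supp(y))$ conjugates of $y$. The implied constants are absolute.
\end{thm}

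\begin{lemma}\label{tensor}
For each $d$ there is $c_d>0$ such that, if $E\le V$ has dimension at most $n/20$, then every non-zero $t\in E^{\otimes d}$ generates a $\widetilde G$-submodule of $V^{\otimes d}$ of dimension at least $c_dn^d$. The same holds for $V^*$.
\end{lemma}

\begin{proof}
Choose $E'\le V$ of dimension $\lfloor n/10\rfloor$ with $E\cap E'=0$. If there is a form, choose $E'$ totally singular and orthogonal to $E$; this is possible because the Witt index is at least $n/2-1$. For every linear map $N\colon E\to E'$, the map $1+N$ is an injective isometry of $E$ into $V$. By Witt's theorem it extends to an isometry of $V$. The extension can be taken in $\widetilde G$, after correcting it on the orthogonal complement of a non-degenerate subspace of dimension at most $n/10$ containing $E$. For $\SL(V)$ the existence of an extension is clear.

Choose $\varphi_1,\dots,\varphi_d\in E^*$ with $(\varphi_1\otimes\dots\otimes\varphi_d)(t)\ne0$. Take independent vectors $e_{ij}\in E'$, for $1\le i\le d$ and $1\le j\le\lfloor n/(10d)\rfloor$, and dual functionals $e_{ij}^*$ vanishing on $E$. For $\mathbf j=(j_1,\dots,j_d)$ put $N_{\mathbf j}(v)=\sum_i\varphi_i(v)e_{ij_i}$. The functional $e^*_{1l_1}\otimes\dots\otimes e^*_{dl_d}$ is non-zero on $(1+N_{\mathbf j})^{\otimes d}t$ exactly when $\mathbf l=\mathbf j$. These $\lfloor n/(10d)\rfloor^d$ translates of $t$ are therefore independent. Finally, $\widetilde G$ acts on $V^*$ as a classical group of the same type.
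\end{proof}

\subsection{Random subspaces}
Below, the centre of $\widetilde G$ acts on each module by scalars, so $G$ acts on its subspaces.

\begin{lemma}\label{subspace}
Let $\mathbf E$ be an $\eps$-invariant random subspace of a module $M$ of dimension $D$. Suppose that $\dim(\mathbf E\cap M')\le\lambda\dim M'$ always holds for all submodules $M'$. Then, for every subspace $U$ of $M$,
\[
\expec\dim(\mathbf E\cap U)\le\lambda\dim U+\eps D^3.
\]
\end{lemma}

\begin{proof}
The function $f(U)=\expec\dim(\mathbf E\cap U)-\lambda\dim U$ satisfies
\[
f(U+U')+f(U\cap U')\ge f(U)+f(U'),\qquad |f(wU)-f(U)|\le|w|\eps D.
\]
Let $U_0$ maximise $f$. While $U_i$ is not a submodule, we can find a strictly larger subspace $U_{i+1}=U_i+wU_0$ with $|w|\le i+1\le D$. Then
\[
f(U_{i+1})\ge f(U_i)+f(wU_0)-f(U_0)\ge f(U_i)-\eps D^2.
\]
After at most $D$ steps we reach a submodule, on which $f\le0$.
\end{proof}

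Since $V$ and $V^*$ are irreducible, an $h^{-8}$-invariant random $e$-dimensional subspace $\mathbf E$ of either of them satisfies
\begin{equation}\label{e:spread}
\expec\dim(\mathbf E\cap U)\le 2e\dim U/n\qquad\text{for every subspace }U.
\end{equation}

\subsection{Orthogonal matrices and models}
For operators on a Euclidean space, $\|\cdot\|$ is the Hilbert--Schmidt norm, $\|\cdot\|_{\op}$ is the operator norm and $\|\cdot\|_1$ is the trace norm. Projections are orthogonal, and $P^\perp=1-P$.

\begin{defn}
A \emph{model of depth $a$} for $\Sigma$ is a homomorphism $\pi$ from the free group on $\Sigma$ to $\mathrm O(r)$, where $r\le h^{11}$, such that each word $w$ of length at most $h^a$ satisfies
\[
\|\pi(w)-1\|\le h^{-a}\ \text{ if $w$ is trivial in $G$},\qquad \|\pi(w)-1\|\ge1/100\ \text{ otherwise}.
\]
\end{defn}

Given an orthogonal representation $\pi$ of the free group, put
\[
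x\cdot F=\pi(x)F\pi(x)^{-1},\qquad A_w=(\pi(w)-1)^T(\pi(w)-1)=(\pi(w)-1)(\pi(w)-1)^T.
\]
Then $0\le A_w\le4$ and $A_{xwx^{-1}}=x\cdot A_w$. The matrix $A_w$ plays the role of the support of a permutation, and $\tr A_w=\|\pi(w)-1\|^2$ plays the role of its size. The identity $UW-WU=(U-1)(W-1)-(W-1)(U-1)$ gives
\begin{equation}\label{e:comm}
\tr A_{[u,w]}\le4\tr(A_uA_w)\le4\tr A_u\,\tr A_w.
\end{equation}

We use two further standard facts. If $f$ is a $K$-Lipschitz function and $F,F'$ are symmetric, then
\begin{equation}\label{e:lip}
\|f(F)-f(F')\|\le K\|F-F'\|,
\end{equation}
as one sees by pairing eigenvectors of $F$ with eigenvectors of $F'$. Next, for $\omega\ge0$ of trace $1$ on a space of dimension $D$, the entropy $\mathsf S(\omega)=-\tr(\omega\log\omega)$ lies in $[0,\log D]$. The quantum Pinsker inequality \cite[Chapter~5]{watrous}, applied to each of $\omega,\omega'$ and their mean, gives
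\begin{equation}\label{e:pinsker}
\mathsf S\Bigl(\frac{\omega+\omega'}2\Bigr)\ge\frac{\mathsf S(\omega)+\mathsf S(\omega')}2+\frac18\|\omega-\omega'\|_1^2.
\end{equation}

\section{Primary machinery}\label{s:machine}

The three parts of this section are independent of one another.

\subsection{Small support gives long ladders}

\begin{prop}\label{ladders}
Let $k$ be a sufficiently large integer. If $B(2)$ contains a non-identity element of support at most $n/k^9$, then $\kappa(h^{17})\ge k$.
\end{prop}

\begin{proof}
Let $e(L)$ be the least support of a non-identity element of $B(L)$. The ratio $\log_2|B(L)|/e(L)$ is non-decreasing in $L$ and lies in $[1/h,h]$. Starting from $L=h^{10}$, replace $L$ by $k^3L$ for as long as this multiplies the ratio by more than $k$. We stop at some $L\le h^{16}$ with
\begin{equation}\label{e:slow}
|B(k^3L)|\le|B(L)|^k,\qquad e(k^3L)\ge e/k,\qquad\text{where }e=e(L)\le n/k^9.
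\end{equation}
Take $u\in B(L)$ of support $e$. By Lemma~\ref{folner}, there is $L'\in[2L,3L]$ such that a uniformly random element of
\[
\mathcal X=\{xux^{-1}\mid x\in B(L')\}\subseteq B(7L)
\]
is $h^{-8}$-invariant. We claim that
\begin{equation}\label{e:few}
|\mathcal X|^k<|B(L)|.
\end{equation}

Suppose not. Then $|B(k^3L)|\le|\mathcal X|^{k^2}$. Put $j=4k^2$ and $D=8j^2e^2/n$, and choose $x_1,\dots,x_j\in\mathcal X$ independently and uniformly. By \eqref{e:spread}, each of $je-\dim\sum E(x_i)$ and $je-\dim\sum E^*(x_i)$ has expectation at most $D/4$. By Lemma~\ref{product}, at least half of all tuples therefore have a product of support at least $je-D$. These products lie in $B(k^3L)$. Hence one of them, say $x$, arises from at least
\[
\tfrac12|\mathcal X|^{j-k^2}\ge|\mathcal X|^{j/2}
\]
tuples. Let $\mathcal Y$ be the set of entries of those tuples, so that $|\mathcal Y|\ge|\mathcal X|^{1/2}$. Put $U=E(x)$. By Lemma~\ref{product} again, $\dim U\le je$ and
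\begin{equation}\label{e:near}
\dim\bigl((E(y)+U)/U\bigr)\le D\qquad\text{for all }y\in\mathcal Y.
\end{equation}

By Lemma~\ref{folner} and \eqref{e:spread}, we can choose $z_j,z_{j-1},\dots,z_1\in B(L)$ in turn so that
\[
\dim\Bigl(z_iU\cap\sum_{l>i}z_lU\Bigr)\le2j^3e^2/n\le jD.
\]
Consider the products $y_1\cdots y_j$ with $y_i\in z_i\mathcal Yz_i^{-1}$. They lie in $B(k^3L)$, and we show that they are distinct. Suppose that $y_1\cdots y_j=y_1'\cdots y_j'$, and let $i$ be the first index with $y_i\ne y_i'$. Then
\[
w=y_i^{-1}y_i'=(y_{i+1}\cdots y_j)(y'_{i+1}\cdots y'_j)^{-1}
\]
is a non-identity element of $B(18L)$. By \eqref{e:near}, the first expression shows that $E(w)\cap z_iU$ has codimension at most $2D$ in $E(w)$. The second shows that $E(w)\cap\sum_{l>i}z_lU$ has codimension at most $2(j-1)D$ in $E(w)$. Thus
\[
\supp(w)\le3jD=O(k^6e^2/n)=O(e/k^3),
\]
contrary to \eqref{e:slow}. So $|B(k^3L)|\ge|\mathcal Y|^j\ge|\mathcal X|^{2k^2}$. This contradiction proves \eqref{e:few}.

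We now build the ladder. Suppose that $i\le k$ and that $u_1,\dots,u_{i-1}$ are conjugates of $u$ by elements of $B(h)$. By \eqref{e:few}, the map $x\mapsto(xu_lx^{-1})_{l<i}$ from $B(L)$ to $\mathcal X^{i-1}$ is not injective. So some $y_i\in B(2L)\setminus\{1\}$ commutes with $u_1,\dots,u_{i-1}$. Lemma~\ref{milnor} supplies a conjugate $u_i$ of $u$, by an element of $B(h)$, that does not commute with $y_i$.
\end{proof}

\subsection{Large diameter gives a model}
We first show that the derivative of a very slowly moving eigenvector lies close to a sum of small, almost invariant subspaces. The only property of $G$ used here is that $|G|\le2^h$.

\begin{lemma}\label{derivative}
For every integer $A\ge1$ there is $B$ with the following property. Let $s$ be uniformly distributed on a symmetric multiset $\Delta$ of at most $h^3$ elements of $G$. Let $\rho$ be a finite-dimensional orthogonal representation of $G$, and let $v$ be a unit vector with $\expec\rho(s)v=(1-\lambda)v$, where $0<\lambda\le h^{-B}$. Then there are at most $A+3$ subspaces $W_j$, each of dimension at most $h^9$, such that for all $s\in\Delta$:
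\begin{itemize}
\item[(i)] the projection $P_j$ onto $W_j$ satisfies $\|P_j\rho(s)-\rho(s)P_j\|\le h^{-A}$;
\item[(ii)] $\lambda^{-1/2}(\rho(s)v-v)$ is within $h^{-A}$ of a sum $\sum_j\xi_j$, where $\xi_j\in W_j$ and $\|\xi_j\|\le h^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For vector-valued functions on $\Delta$, write $(\beta,\zeta)=\expec\langle\beta(s),\zeta(s)\rangle$, and let $\|\cdot\|_2$ be the associated norm. Put $b(s)=\lambda^{-1/2}(\rho(s)v-(1-\lambda)v)$. Then $b$ has mean zero, $\|b\|_2^2\le2$ and $\|b(s)\|\le h^2$. Moreover, $b(s)$ is at distance $\sqrt\lambda$ from the vector in (ii).

\smallskip
\emph{Claim.} For every integer $A'\ge1$ there is $B'$ such that the following holds if $\lambda\le h^{-B'}$. Let $R$ be an operator with $\|R\|_{\op}\le1$ and $\|R\rho(s)-\rho(s)R\|_{\op}\le h^{-B'}$ for all $s\in\Delta$. Suppose that $\|Rb\|_2\ge h^{-A-2}$. Then there is a projection $P$ of rank at most $h^9$ with
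\[
\|P\rho(s)-\rho(s)P\|\le h^{-A'}\quad(s\in\Delta),\qquad\|P^\perp Rb\|_2\le\|Rb\|_2/h.
\]

The lemma follows from the claim. Start with $R_0=1$, apply the claim to $R_{j-1}$ to obtain $P_j$, and put $R_j=P_j^\perp R_{j-1}$. After $p\le A+3$ steps we have $\|R_pb\|_2<h^{-A-2}$, and
\[
b(s)=\sum_{j\le p}P_jR_{j-1}b(s)+R_pb(s).
\]
The exponents $A'\geq A$ for the successive steps are fixed in advance, in reverse order. Each is taken to exceed by $1$ the values of $B'$ needed at all later steps.

To prove the claim, put $\beta=Rb/\|Rb\|_2$, $\alpha=h^{-4}$ and $t=h^{2A'+33}$. Define maps on operators by
\[
\mathcal T(F)=\expec\,\rho(s)F\rho(s)^{-1},\qquad\mathcal A=\frac1t\sum_{i=0}^{t-1}\mathcal T^i.
\]
Both are self-adjoint contractions for the Hilbert--Schmidt norm, and both preserve positivity. For a vector-valued function $\zeta$ on $\Delta$, put $Q_\zeta=\expec\,\zeta(s)\zeta(s)^T$. Choose $\zeta$ to maximise
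\[
2(\beta,\zeta)-\alpha\|\zeta\|_2^2-\tfrac12\|\mathcal AQ_\zeta\|^2.
\]
Write $D=\mathcal A^2Q_\zeta\ge0$ and $\sigma=\|\mathcal AQ_\zeta\|$. The first variation gives $\beta(s)=(\alpha+D)\zeta(s)$. Hence $\zeta$ has mean zero, $\|\zeta\|_2\le h^4$, $\|\zeta(s)\|\le h^6$, and
\begin{equation}\label{e:el}
(\beta,\zeta)=\alpha\|\zeta\|_2^2+\sigma^2.
\end{equation}

We bound the left side using a random walk. Let $N=t^2h^{16}$, let $s_1,\dots,s_N$ be independent copies of $s$, and let $X_i=s_1\cdots s_i$. The martingale sums
\[
Y=\sum_{i=0}^{N-1}\rho(X_i)\beta(s_{i+1}),\qquad Y'=\sum_{i=0}^{N-1}\rho(X_i)\zeta(s_{i+1})
\]
satisfy $\expec\|Y\|^2=N$, $\expec\|Y'\|^2\le Nh^8$ and $\expec\langle Y,Y'\rangle=N(\beta,\zeta)$. Moving $R$ past each $\rho(X_i)$ and telescoping, we find that for large $B'$ the vector $Y$ is always within distance $1$ of
\[
y(X_N)=\frac{R(\rho(X_N)v-v)}{\sqrt\lambda\,\|Rb\|_2}.
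\]
This last vector takes at most $2^h$ values.

For a fixed unit vector $\xi$, split the sum $\langle\xi,Y'\rangle$ into blocks of $t$ consecutive terms. Given the past, each block has mean zero, absolute value at most $th^6$, and variance at most $t\|\mathcal AQ_\zeta\|_{\op}\le t\sigma$. Freedman's inequality~\cite{freedman} gives
\[
\Prob(|\langle\xi,Y'\rangle|\ge u)\le2\exp\Bigl(-\frac{u^2}{2N\sigma+2th^6u}\Bigr).
\]
Let $\xi$ range over the directions of the non-zero values of $y(X_N)$. A union bound gives
\[
\bigl(\expec\max_\xi\langle\xi,Y'\rangle^2\bigr)^{1/2}=O(\sqrt{hN\sigma}+th^7).
\]
By the Cauchy--Schwarz inequality,
\[
N(\beta,\zeta)\le\expec\langle y(X_N),Y'\rangle+\expec\|Y'\|\le(\sqrt N+1)\,O(\sqrt{hN\sigma}+th^7)+\sqrt Nh^4.
\]
Thus $(\beta,\zeta)\le O(\sqrt{h\sigma})+1$. Together with \eqref{e:el}, this gives $\sigma=O(h^{1/3})$, and then $\alpha\|\zeta\|_2^2+\sigma^2\le h$.

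Since $\|D\|^2\le\sigma^2\le h$, at most $h^9$ eigenvalues of $D$ are at least $\alpha$. So $[\alpha,2\alpha]$ contains an interval of length $h^{-14}$ free of eigenvalues. Let $P$ be the spectral projection of $D$ for the eigenvalues above that interval. It has rank at most $h^9$, and
\[
\|P^\perp\beta\|_2\le3\alpha\|\zeta\|_2\le3\sqrt{\alpha h}\le1/h.
\]
Finally, $(1-\mathcal T)\mathcal A=(1-\mathcal T^t)/t$, so
\[
\expec\|\rho(s)D\rho(s)^{-1}-D\|^2=2\tr\bigl(D\,(1-\mathcal T)D\bigr)\le4h/t.
\]
As $P$ is an $h^{14}$-Lipschitz function of $D$, inequality \eqref{e:lip} gives $\|P\rho(s)-\rho(s)P\|\le2h^{16}/\sqrt t\le h^{-A'}$ for every $s\in\Delta$.
\end{proof}

The subspaces $W_j$ carry approximate representations, but these need not be faithful. We obtain faithfulness by making an extremal choice of generating set. The choice has to be made so that a short element of small support survives.

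\begin{prop}\label{model}
For every integer $a\ge2$ there is $C$ with the following property. Let $S$ generate $G$, let $g\in S\setminus\{1\}$, and suppose that $\diam(\Gamma(G,S))\ge h^C$. Then $G$ has a generating set $\Sigma$ that admits a model of depth $a$, and for which $B(2)$ contains a non-identity element of support at most $2\supp(g)$.
\end{prop}

\begin{proof}
Let $\rho$ be the regular representation of $G$ on real functions of sum zero. For $J\ge0$, define
\[
\Lambda_J=\min_{T,v}\ \sum_{t\in T}\ \sum_{|i|\le J}\|\rho(g^{-i}tg^i)v-v\|^2,
\]
where $T$ ranges over the generating sets of $G$, and $v$ over the unit vectors. This is non-decreasing in $J$. Some element of $G$ moves $v$ by at least $1$, so $\Lambda_0\ge|G|^{-2}\ge4^{-h}$.

Choose a generating set $S_0\subseteq S$ with $g\in S_0$ and $|S_0|\le h+1$. The diameter of $\Gamma(G,S_0)$ is at most $O(h)$ divided by the spectral gap of its lazy random walk. So there is a unit vector $v$ with $\|\rho(s)v-v\|^2=O(h^{2-C})$ for all $s\in S_0$, and hence $\Lambda_{2h+1}\le h^{7-C}<1$. It follows that
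\begin{equation}\label{e:extremal}
\Lambda_J\le2\Lambda_{J-1}\qquad\text{for some }1\le J\le2h+1.
\end{equation}

Let $T$ and $v$ attain $\Lambda_J$. We may take $T$ irredundant, so that $|T|\le h$. Put
\[
\Sigma=T\cup g^{-1}Tg\cup gTg^{-1}.
\]
Some $t\in T$ does not commute with $g$, and then $[t,g]\in B(2)$ is non-trivial and has support at most $2\supp(g)$.

Write $x^{(i)}=g^{-i}xg^i$. Let $\Delta$ be the multiset of the elements $t^{(i)}$ and their inverses, for $t\in T$ and $|i|\le J$. By minimality, $v$ is an eigenvector of the average of $\rho$ over $\Delta$. Its eigenvalue is $1-\lambda$, where $\lambda=\Lambda_J/|\Delta|$. Choose $A$ large in terms of $a$, and $C$ large in terms of $A$, and apply Lemma~\ref{derivative}.

If $s\in\Sigma$ and $|i|\le J-1$, then $s^{(i)}\in\Delta$. Let $\pi_{ij}(s)$ be the orthogonal factor in the polar decomposition of $P_j\rho(s^{(i)})|_{W_j}$. Extend $\pi_{ij}$ to the free group on $\Sigma$. By Lemma~\ref{derivative}(i) and induction on length,
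\begin{equation}\label{e:intertwine}
\|\rho(w^{(i)})P_j-\pi_{ij}(w)P_j\|\le2|w|h^{-A}
\end{equation}
for every word $w$. Let $\pi$ be the direct sum of all the $\pi_{ij}$. Its dimension is at most $h^{11}$. By \eqref{e:intertwine}, it satisfies the condition on trivial words in the definition of a model.

Suppose that a non-trivial word $w_0$ of length at most $h^a$ has $\|\pi(w_0)-1\|<1/100$. By Lemma~\ref{milnor}, we can define non-trivial words $w_{l+1}=[w_l,z_lw_lz_l^{-1}]$ with $|z_l|\le h$. Then $|w_l|\le5^lh^a$, and \eqref{e:comm} gives $\|\pi(w_l)-1\|\le50^{-l}$. Fix $l=\lceil(a+7)\log_{10}h\rceil$, and put $\ell=2\cdot5^lh^a$ and $\theta=50^{-l}$. Then
\[
\ell\theta\le2h^{-7},\qquad\ell\le h^{2a+8}.
\]
By Lemma~\ref{milnor}, some set $T'$ of at most $h$ conjugates of $w_{l+1}$ by words of length at most $h$ generates $G$. Each element of $T'$ has the form $[x,y]$, where $x$ and $y$ are conjugates of $w_l$ of length at most $\ell$.

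Let $|i|\le J-1$. Expand $(\rho(y^{(i)})-1)v$ as a telescoping sum over the letters of $y$. Lemma~\ref{derivative}(ii) and \eqref{e:intertwine} give
\[
\|(\rho(x^{(i)})-1)(\rho(y^{(i)})-1)v\|=O_A\bigl(\sqrt\lambda\,\ell h^2(\theta+\ell h^{-A})\bigr)\le\sqrt\lambda\,h^{-4}.
\]
The same holds with $x$ and $y$ interchanged. Subtracting, we get $\|\rho([x,y]^{(i)})v-v\|\le2\sqrt\lambda\,h^{-4}$. Using $T'$ and $v$ in the definition of $\Lambda_{J-1}$ now gives
\[
\Lambda_{J-1}\le h(4h+1)\cdot4\lambda h^{-8}<\Lambda_J/2,
\]
contrary to \eqref{e:extremal}. So no such $w_0$ exists, and $\pi$ is a model of depth $a$.
\end{proof}

\subsection{Conjugates that commute}
The next lemma expresses a property of classical groups that alternating groups do not have.

\begin{lemma}\label{centralise}
For each $d\ge2$ there is $c'_d>0$ with the following property. Let $X$ and $X'$ be $h^{-10d}$-invariant random elements, each of a non-identity conjugacy class. Let $H$ be a subgroup of $G$ with $\Prob(X\in H)\ge\alpha\ge h^{-d}$. Then
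\[
\Prob(X'\notin C_G(H))\ge c'_d\,\alpha^{1/d}.
\]
\end{lemma}

\begin{proof}
Let $\beta\le1/20$ be a small multiple of $\alpha^{1/d}$, the multiple depending only on $d$. We first find $y\in H$ of support at least $\beta n$. This is immediate unless the support $e$ of $X$ is less than $\beta n$. In that case apply Lemma~\ref{subspace} to $E(X)^{\otimes d}\le V^{\otimes d}$. By Lemma~\ref{tensor}, we may take $\lambda=e^d/(c_dn^d)$. For $U\le V$, testing against $U^{\otimes d}$ gives
\[
\expec\Bigl(\frac{\dim(E(X)\cap U)}e\Bigr)^d\le\frac1{c_d}\Bigl(\frac{\dim U}n\Bigr)^d+h^{-7d}.
\]
So, if $\dim U\le3\beta n$, then $\dim(E(X)\cap U)\ge e/4$ with probability at most $\alpha/4$. The same holds for $E^*(X)$.

Put $j=\lceil2\beta n/e\rceil$, so that $je<3\beta n$. We can choose values $x_1,\dots,x_j\in H$ of $X$ in turn, each of which increases the dimensions of both $\sum E(x_i)$ and $\sum E^*(x_i)$ by at least $3e/4$. By Lemma~\ref{product}, the element $y=x_1\cdots x_j$ has support at least $je/2\ge\beta n$.

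By Theorem~\ref{t:ls}, some $t=O(1/\beta)$ conjugates of $y$ generate $G$. Let $\Ad$ be the faithful conjugation representation of $G$ on $\End(V)$. Let $M\le\End(\End(V))$ be the span of the image under $\Ad$ of the class of $X'$. Then $G$ acts on $M$ by conjugation. Denote the fixed spaces of $G$ and of $y$ by $M^G$ and $M^y$. The space $M^G$ is an intersection of $t$ translates of $M^y$, so
\[
\dim(M/M^y)\ge\dim(M/M^G)/t.
\]
The image of $\Ad X'$ in $M/M^G$ spans a line that lies in no proper submodule. Apply Lemma~\ref{subspace} to this line and the subspace $M^y/M^G$, with $\lambda=1/\dim(M/M^G)$. It shows that $X'$ commutes with $y$ with probability at most $1-1/t+h^{12-10d}$. Since $t=O_d(h)$, this is at most $1-1/(2t)$.
\end{proof}

We shall have only statistical information about which conjugates commute. The following lemma converts such information into a subgroup to which Lemma~\ref{centralise} applies.

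\begin{lemma}\label{margin}
There is an absolute integer $d\ge2$ such that the following holds for every sufficiently large integer $K\le h^2$. Let $X$ and $X'$ be as in Lemma~\ref{centralise}, with values in a ball $B(L)$ for which $\kappa(L)\le K$. Let $\xi$ and $\xi'$ be random unit vectors in a Euclidean space, and let $\mathcal G$ be an event of probability at least $1/2$. Suppose that $(X,\xi,\mathcal G)$ is independent of $(X',\xi')$, and that $\langle\xi,\xi'\rangle\ge1/128$ whenever $[X,X']\ne1$. Then
\[
p:=\Prob\bigl(\mathcal G\text{ and }\langle\xi,\xi'\rangle>1/1000\bigr)\ge K^{-1/30}.
\]
\end{lemma}

\begin{proof}
Choose $D$ independent, uniformly random hyperplanes through the origin. Two unit vectors at angle $\theta$ are separated by each of them with probability $\theta/\pi$. Let $\theta_0$ be the mean of $\arccos(1/128)$ and $\arccos(1/1000)$. Call two vectors \emph{close} if at most $D\theta_0/\pi$ of the hyperplanes separate them. By the inequalities of Hoeffding and Markov, we can take $D=O(\log K)$ and fix the hyperplanes so that
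\begin{align*}
\Prob([X,X']\ne1\text{ and $\xi,\xi'$ are not close})&\le3K^{-4},\\
\Prob(\mathcal G\text{ and $\xi,\xi'$ are close})&\le3(p+K^{-4}).
\end{align*}
Partition $\mathcal G$ into $2^D$ events, according to the side of each hyperplane on which $\xi$ lies. Discard the parts of probability less than $2^{-D-3}$. For each of the two displayed events, also discard the parts on which its conditional probability exceeds eight times the displayed bound. The discarded parts have total probability at most $3/8$, so some part $\mathcal G_0$ remains.

On $\mathcal G_0$, closeness depends only on $\xi'$. There is thus an event $\mathcal G'$, determined by $\xi'$, with
\begin{equation}\label{e:rectangle}
\Prob(\mathcal G')\ge1-O(p+K^{-4}),\qquad\Prob(\mathcal G'\text{ and }[X,X']\ne1\mid\mathcal G_0)=O(K^{-4}).
\end{equation}

Let $X_1,\dots,X_{8K}$ be independent copies of $X$ conditioned on $\mathcal G_0$. Let $\mathcal C_j$ be the set of elements of $B(L)$ commuting with $X_1,\dots,X_j$. The strict decreases in the chain $(\mathcal C_j)$ give a ladder in $B(L)$, so there are at most $K$ of them. Hence $\Prob(\mathcal C_{j+1}\ne\mathcal C_j)\le1/8$ for some $j<8K$. Also, \eqref{e:rectangle} gives $\Prob(X'\notin\mathcal C_j)=O(p+K^{-3})$. By Markov's inequality, we can fix $X_1,\dots,X_j$ so that $H=C_G(\mathcal C_j)$ satisfies
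\[
\Prob(X\in H\mid\mathcal G_0)\ge\tfrac12,\qquad\Prob(X'\notin C_G(H))=O(p+K^{-3}).
\]
Then $\Prob(X\in H)\ge2^{-D-4}\ge K^{-C_0}$ for an absolute integer $C_0\ge1$, which does not depend on $d$. Take $d=60C_0$. Lemma~\ref{centralise} gives $K^{-1/60}=O(p+K^{-3})$, and the result follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

One more tool is needed, a finite form of the mean ergodic theorem.

\begin{lemma}\label{average}
Let $\pi$ be an orthogonal representation of the free group on $\Sigma$, let $F$ be a matrix, and let $R,k$ be positive integers. Some convex combination $F'$ of the matrices $x\cdot F$ with $|x|\le Rk^2$ satisfies $\|x\cdot F'-F'\|\le2\|F\|/k$ for all $|x|\le R$.
\end{lemma}

\begin{proof}
Let $F_i$ be the point of least norm in the convex hull $\mathcal K_i$ of $\{x\cdot F\mid|x|\le iR\}$. For some $i<k^2$ we have $\|F_i\|^2-\|F_{i+1}\|^2\le\|F\|^2/k^2$. Every $Y\in\mathcal K_{i+1}$ satisfies $\|Y-F_{i+1}\|^2\le\|Y\|^2-\|F_{i+1}\|^2$. Apply this to $Y=F_i$ and to $Y=x\cdot F_i$, and take $F'=F_i$.
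\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We fix absolute constants in the following order. Let $d$ be as in Lemma~\ref{margin}. Let $\eta>0$ be small, with $1/\eta$ an integer. Let $b$ be an even integer that is large in terms of $\eta$, and put $a=10d+17+14b$. Let $C$ be given by Proposition~\ref{model}. Constants implied by $O(\cdot)$ below do not depend on $\eta$.

Suppose that $\diam(\Gamma(G,S))\ge h^C$. Take $\Sigma$ and a model $\pi$ of depth $a$ and dimension $r$ from Proposition~\ref{model}. All lengths now refer to $\Sigma$. The ball $B(2)$ contains a non-identity element of support at most
\[
\frac{2n}{(\log\log|G|)^{20}}\le\frac n{\lceil(\log h)^2\rceil^9}.
\]
So $\kappa(h^{17})\ge(\log h)^2$, by Proposition~\ref{ladders}. We shall contradict Lemma~\ref{margin}.

\medskip
\emph{Step 1: choice of scale.}
Let $m(L)$ be the least value of $\tr A_w$ over non-trivial words of length at most $L$. For $1\le L\le h^a$ we have $10^{-4}\le m(L)\le4h^{11}$. Start with $L=h^{10d+17}$, and put $k=\kappa(L)$. If the ratio $\kappa/m$ grows by a factor of more than $k$ between $L$ and $Lk^b$, replace $L$ by $Lk^b$, update $k$, and repeat. The ratio can grow by a factor of at most $h^{13}$ in all, so $L$ grows by a factor of at most $h^{13b}$. We stop with
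\[
k=\kappa(L)\ge(\log h)^2,\qquad Lk^b\le h^a,\qquad\kappa(Lk^b)\le k^2,\qquad m(Lk^b)\ge m(L)/k.
\]
Consider the lengths $Lk^{b/2}(30/\eta)^i$ for $0\le i\le\lceil\log_2k\rceil$. Since $b$ is large, one of them, say $\ell$, satisfies
\[
Lk^{6+5/\eta}\le\ell,\qquad30\ell/\eta\le Lk^b,\qquad m(30\ell/\eta)\ge m(\ell)/2.
\]
Put $m=m(\ell)$. Choose a non-trivial word $\gamma$ with $|\gamma|\le\ell$ such that $A=A_\gamma$ has trace $m$. Note that $\|A\|^2\le4m$. By \eqref{e:comm},
\begin{equation}\label{e:gap}
\tr(A_uA_w)\ge m/8\quad\text{whenever $u,w$ do not commute and }|u|+|w|\le15\ell/\eta.
\end{equation}

Call a matrix $F$ \emph{$R$-steady} if $\|x\cdot F-F\|=o(\sqrt m)$ uniformly for $|x|\le R$. For such $F$ and $x$ we have $\tr(A\,(x\cdot F))=\tr(AF)+o(m)$, and the same holds for any conjugate of $A$.

\medskip
\emph{Step 2: a small steady subspace.}
We choose a steady projection of small rank that captures as much of $A$ as possible. Put $\tau=k^{-1/10}$, and define
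\[
\varphi(F)=\tr(AF)-\tau\tr F,\qquad\Phi(R)=\max_{0\le F\le1}\ \min_{|x|\le R}\varphi(x\cdot F).
\]
The function $\Phi$ is non-increasing, with values in $[0,m]$. So there is $R=Lk^{2+5i}$, with $0\le i<1/\eta$, such that
\begin{equation}\label{e:plateau}
\Phi(R)\le\Phi(Rk^5)+\eta m.
\end{equation}
Note that $Rk^3=o(\ell)$. We claim that there is an $Rk^3$-steady projection $Z$ with
\begin{equation}\label{e:Z}
\varphi(Z)\ge\Phi(Rk^5)-o(m),\qquad\rank Z\le2m/\tau.
\end{equation}

A matrix attaining $\Phi(Rk^5)$ has trace at most $m/\tau$. Applying Lemma~\ref{average} to it gives $F$ with $0\le F\le1$ and
\[
\tr F\le mk^{1/10},\qquad\varphi(F)\ge\Phi(Rk^5),\qquad\|x\cdot F-F\|\le2\sqrt m\,k^{-19/20}\quad(|x|\le Rk^3).
\]
For $0<\theta<1$, let $Z_\theta$ be the spectral projection of $F$ for the eigenvalues above $\theta$. Let $n_\theta$ be the number of eigenvalues in $(\theta,\theta+k^{-1/2}]$. At most $mk^{3/10}$ eigenvalues exceed $k^{-1/5}$, so the integral of $n_\theta$ over $[k^{-1/5},1]$ is at most $mk^{-1/5}$. Hence $n_\theta\le mk^{-1/10}$ for all $\theta$ outside a set of measure $o(1)$.

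For these $\theta$, the projection $Z_\theta$ is within $\sqrt{n_\theta}=o(\sqrt m)$ of a $k^{1/2}$-Lipschitz function of $F$. By \eqref{e:lip}, it is $Rk^3$-steady. Since $\int_0^1\varphi(Z_\theta)\,d\theta=\varphi(F)$ and $\varphi(Z_\theta)\le m$, one of these projections satisfies the first inequality in \eqref{e:Z}. The second inequality follows from the first.

\medskip
\emph{Step 3: a short word that almost fixes this subspace pointwise.}
We claim that some non-trivial word $\delta$ satisfies
\begin{equation}\label{e:delta}
|\delta|\le4L,\qquad\|(\pi(\delta)-1)Z\|^2\le\eta m.
\end{equation}
This is the only place where we use the fact that there is a long ladder. Take words $u_1,\dots,u_k,y_1,\dots,y_k$ of length at most $L$ forming a ladder. Suppose that \eqref{e:delta} fails for each of the non-trivial words $\delta_i=y_i^{-1}u_iy_iu_i^{-1}$. In particular, $Z\ne0$.

Let $Y_i=y_{i+1}^{e_{i+1}}\cdots y_k^{e_k}$, where the exponents are independent and uniform in $\{0,1\}$. Regard $\pi(Y_i)Z/\|Z\|$ as a unit vector in the $r^2$-dimensional space of matrices. Let $\omega_i$ be the expectation of the projection onto this vector. Define $\omega_i'$ in the same way from $y_iY_i$. Then
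\[
\mathsf S(\omega_i')=\mathsf S(\omega_i),\qquad\omega_{i-1}=(\omega_i+\omega_i')/2.
\]
The word $u_i$ commutes with $Y_i$, and $Z$ is $kL$-steady. As $\pi$ is a model, it follows that
\begin{align*}
\|u_i\cdot(\pi(Y_i)Z)-\pi(Y_i)Z\|&=o(\sqrt m),\\
\|u_i\cdot(\pi(y_iY_i)Z)-\pi(y_iY_i)Z\|&=\|(\pi(\delta_i)-1)\pi(Y_i)Z\|+o(\sqrt m)\\
&=\|(\pi(\delta_i)-1)Z\|+o(\sqrt m).
\end{align*}
The quadratic form $F\mapsto\|u_i\cdot F-F\|^2$ has operator norm at most $4$. Its expectations under $\omega_i'$ and $\omega_i$ differ by at least $(\eta-o(1))m/\|Z\|^2\ge\eta\tau/3$. So $\|\omega_i'-\omega_i\|_1\ge\eta\tau/12$. Summing \eqref{e:pinsker} over $i$ gives
\begin{equation}\label{e:entropy}
\frac k8\Bigl(\frac{\eta\tau}{12}\Bigr)^2\le\mathsf S(\omega_0)\le2\log r\le22\log h.
\end{equation}
This is impossible, because $k\tau^2=k^{4/5}\ge(\log h)^{8/5}$. Fix $\delta$ as in \eqref{e:delta}.

By Lemma~\ref{milnor}, some $\gamma_1=z\gamma z^{-1}$ with $|z|\le h$ does not commute with $\delta$. Put $\gamma_2=\delta^{-1}\gamma_1\delta$, so that $\gamma_1^{-1}\gamma_2$ is non-trivial.

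\medskip
\emph{Step 4: dispersing what lies outside the subspace.}
Put
\[
A'=\tfrac12Z^\perp(A_{\gamma_1}+A_{\gamma_2})Z^\perp.
\]
We claim that there is a random word $w$ of length at most $Rk^2$ with
\begin{equation}\label{e:disperse}
\tr\bigl(\expec(w\cdot A')-\tau\bigr)_+\le2\eta m.
\end{equation}
Here $M_+$ denotes the positive part of a symmetric matrix $M$, so that $\tr M_+=\max_{0\le F\le1}\tr(MF)$.

If the claim fails, the minimax theorem gives $F$ with $0\le F\le1$ such that
\[
\tr((w\cdot A')F)-\tau\tr F>2\eta m\qquad\text{for all }|w|\le Rk^2.
\]
In particular $\tr F\le m/\tau$. Lemma~\ref{average} then gives an $R$-steady matrix $F'$ with $0\le F'\le1$ and $\tr(A'F')-\tau\tr F'>2\eta m$. The matrix $Z^\perp F'Z^\perp$ is also $R$-steady. Since $A_{\gamma_1}$ and $A_{\gamma_2}$ are conjugates of $A$ by words of length at most $R$, we get
\[
\tr(AZ^\perp F'Z^\perp)=\tr(A'F')+o(m).
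\]
The matrix $F''=Z+Z^\perp F'Z^\perp$ is $R$-steady and lies between $0$ and $1$. By \eqref{e:Z},
\[
\Phi(R)\ge\varphi(F'')-o(m)\ge\Phi(Rk^5)+2\eta m-o(m).
\]
This contradicts \eqref{e:plateau} and proves the claim.

By Lemma~\ref{folner}, there is a random word of length at most $L$ whose value in $G$ is $h^{-10d}$-invariant under left multiplication. Let $x_0$ and $x'$ be copies of it, independent of each other and of $w$. Put $x=x_0w$ and $\bar A=\expec(x\cdot A')$. By \eqref{e:disperse} and convexity, $\tr(\bar A-\tau)_+\le2\eta m$. Let $Q$ be the spectral projection of $\bar A$ for the eigenvalues above $2\tau$. Then $\tr(\bar AQ)\le4\eta m$, so the event
\[
\mathcal G=\{\tr((x\cdot A')Q)\le8\eta m\}
\]
has probability at least $1/2$.

Let $\Xi$ be any fixed matrix with $\|\Xi\|_{\op}\le2$ and $\|\Xi\|^2=m$. On $\mathcal G$ we have $\|(x\cdot A')^{1/2}Q\Xi\|^2\le32\eta m$. Also $\expec\|(x\cdot A')^{1/2}Q^\perp\Xi\|^2\le2\tau m$. So $\|(x\cdot A')^{1/2}\Xi\|^2=O(\eta m)$ on $\mathcal G$, except on an event of probability at most $2\tau/\eta$. Write $U_i=\pi(x\gamma_ix^{-1})$ for $i=1,2$. Since $Z$ is $Rk^3$-steady, it follows that
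\begin{equation}\label{e:outside}
\|(U_i-1)Z^\perp\Xi\|=O(\sqrt{\eta m})\qquad(i=1,2)
\end{equation}
on $\mathcal G$, except on the same event.

\medskip
\emph{Step 5: two words whose conjugates nearly always commute.}
The word $\gamma$ is too long for the steadiness of $Z$ to apply to it, so $U_1$ need not come close to preserving the range of $Z$. We get round this by choosing a conjugate of $\gamma$ that has almost as little weight on $Z$ as possible.

Let $f(j)$ be the minimum of $\tr((y\cdot A)Z)$ over words $y$ with $|y|\le3j\ell$. This is non-increasing in $j$ and lies in $[0,m]$. Hence $f(j+1)\ge f(j)-\eta m$ for some $j<1/\eta$. Let $y$ attain $f(j)$, and define independent random words
\[
X=x\gamma_1^{-1}\gamma_2x^{-1},\qquad X'=(x'y)\gamma(x'y)^{-1}.
\]
Each is an $h^{-10d}$-invariant random element of a non-identity conjugacy class of $G$. Moreover $|X|\le3\ell$ and $|X'|\le8\ell/\eta$.

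Put $\Xi=\pi(X')-1$, and suppose that \eqref{e:outside} holds for this $\Xi$. We show that
\begin{equation}\label{e:small}
\tr(A_XA_{X'})=\|(U_2-U_1)\Xi\|^2=O(\sqrt\eta\,m).
\end{equation}
Since $Z$ is $L$-steady, $\|Z\Xi\|^2=f(j)+o(m)$. The word $x\gamma_1x^{-1}x'$ has length at most $3\ell$, so
\[
\|ZU_1\Xi\|^2\ge f(j+1)\ge\|Z\Xi\|^2-2\eta m.
\]
By \eqref{e:outside}, the matrix $ZU_1\Xi$ is within $O(\sqrt{\eta m})$ of $ZU_1Z\Xi$. Therefore
\begin{equation}\label{e:leak}
\|Z^\perp U_1Z\Xi\|^2=\|Z\Xi\|^2-\|ZU_1Z\Xi\|^2=O(\sqrt\eta\,m).
\end{equation}
Now $U_2=W^{-1}U_1W$, where $W=\pi(x\delta x^{-1})$. By \eqref{e:delta} and the steadiness of $Z$, we have $\|(W^{\pm1}-1)Z\|=O(\sqrt{\eta m})$. Write
\[
(U_2-U_1)Z\Xi=W^{-1}U_1(W-1)Z\Xi+(W^{-1}-1)ZU_1Z\Xi+(W^{-1}-1)Z^\perp U_1Z\Xi.
\]
The first two terms have norm $O(\sqrt{\eta m})$. The third has norm $O(\eta^{1/4}\sqrt m)$, by \eqref{e:leak}. Finally, $(U_2-U_1)Z^\perp\Xi$ has norm $O(\sqrt{\eta m})$, by \eqref{e:outside}. This proves \eqref{e:small}.

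Both $A_X$ and $A_{X'}$ have trace at most $4m$, and so norm at most $4\sqrt m$. Divide them by $4\sqrt m$, and complete them to unit vectors $\xi$ and $\xi'$ using two additional orthogonal coordinates, one for each. Then
\[
\langle\xi,\xi'\rangle=\tr(A_XA_{X'})/(16m).
\]
By \eqref{e:gap}, this is at least $1/128$ whenever $X$ and $X'$ do not commute. If $\eta$ is small enough, \eqref{e:small} makes it at most $1/1000$ whenever \eqref{e:outside} holds. Since $\Xi$ is independent of $x$, Step~4 gives
\[
\Prob\bigl(\mathcal G\text{ and }\langle\xi,\xi'\rangle>1/1000\bigr)\le2k^{-1/10}/\eta.
\]
On the other hand, $X$ and $X'$ lie in $B(Lk^b)$, and $\kappa(Lk^b)\le k^2$. Lemma~\ref{margin}, with $K=k^2$, shows that the same probability is at least $k^{-1/15}$. This is a contradiction, because $k\to\infty$.

Hence $\diam(\Gamma(G,S))<h^C$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
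By a theorem of Babai~\cite{babai}, the directed diameter is bounded by a fixed polynomial in $\diam(\Gamma(G,S))$ and $\log|G|$. It therefore suffices to bound the undirected diameter. We may assume that $G$ is large, and we use the classification of finite simple groups. Let $N$ be the size of the class of $g$.

If $G$ is classical, Theorem~\ref{t:ls} gives $\log|G|=O(n\log N/\supp(g))$. So $\supp(g)=O(n/(\log\log|G|)^{21})$, and Theorem~\ref{main} applies. In $\Alt(n)$, a permutation moving at least $n/4$ points has at least $|G|^{c_0}$ conjugates, for an absolute $c_0>0$. So $g$ moves fewer than $n/4$ points, and \cite{bbs} applies. The exceptional groups of Lie type are covered by \cite{bgt,ps}.
\end{proof}

\section{Improving Theorem~\ref{main}}\label{s:closing}

We have not tried to optimise the exponent $20$. The constant $c$ produced by the proof is very large.

The factor $\log\log|G|$ itself has a single source, the term $\log r$ in \eqref{e:entropy}. To exceed it, a ladder must be longer than the logarithm of the dimension of the model. This requirement cannot be dropped from Step~3. An extraspecial group of order $2^{1+2k}$ and plus type contains a ladder of length $k$. It also has an orthogonal representation of dimension $2^k$ in which every non-identity element has non-positive trace. For a generator of support $\delta n$, with $\delta$ fixed, Proposition~\ref{ladders} gives only a ladder of bounded length. A linear analogue of the theorems of \cite{bbs,bghhss} with no logarithmic loss therefore needs a further idea.

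The hypothesis on the support is used only to produce the ladder. Proposition~\ref{model} holds for any $g\ne1$, and Steps~1--5 apply to any generating set that has a sufficiently deep model. So, if Conjecture~\ref{babai} fails for classical groups, then there are classical groups of arbitrarily large dimension with generating sets that have models of any prescribed depth and satisfy $\kappa(h^{17})<(\log h)^2$. Showing that no such generating sets exist would prove the conjecture for all classical groups. We have not been able to do this.

\end{document}
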